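\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\newtheorem{coralph}[theoalph]{Corollary}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\newtheorem{quest}[theo]{Question}

\newcommand{\cstar}{$\mathrm{C}^*$}
\newcommand{\bN}{\mathbb N}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\sB}{\mathscr B}
\newcommand{\sK}{\mathscr K}
\newcommand{\kG}{\mathfrak G}
\newcommand{\kB}{\mathfrak B}
\newcommand{\e}{\varepsilon}
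\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\CH}{\mathsf{CH}}
\newcommand{\OCA}{\mathsf{OCA}}
\newcommand{\RC}{\mathsf R^{\mathsf{Cohen}}}
\newcommand{\covM}{\operatorname{cov}(\mathscr M)}
\newcommand{\Fin}{\operatorname{Fin}}
\newcommand{\Fn}{\operatorname{Fn}}

\begin{document}

\title[The Calkin algebra in Cohen's model]{Does the Calkin algebra have outer automorphisms in Cohen's model?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 03E35, 46L40.}
\keywords{Calkin algebra, corona algebras, automorphisms, Cohen forcing}

\begin{abstract}
By a theorem of Phillips and Weaver, the Continuum Hypothesis ($\CH$) implies that the Calkin algebra has outer automorphisms. By a theorem of Farah, the Open Colouring Axiom implies that it has none. Both axioms fail in Cohen's model for the negation of $\CH$, and Shelah and Stepr\=ans showed that $\cP(\bN)/\Fin$ has nontrivial automorphisms there.

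We prove that all automorphisms of the Calkin algebra are nevertheless inner in this model. The same holds whenever more than continuum many Cohen reals are added to a model of $\ZFC$, and so the rigidity of the Calkin algebra is compatible with an arbitrarily large continuum. More generally, in these models all isomorphisms between coronas of separable, non-unital \cstar-algebras that are simple, primitive, or stable are Borel. The proof combines a reflection principle for Borel sets, denoted $\RC$, with a countable forcing notion that adds a multiplier satisfying prescribed intertwining relations.
\end{abstract}

\maketitle

\section{Introduction}

The Calkin algebra $\sB(H)/\sK(H)$ is the quotient of the algebra of bounded operators on a separable, infinite-dimensional Hilbert space by the ideal of compact operators. The question whether it has an outer automorphism goes back to the work of Brown, Douglas, and Fillmore \cite{BDF}, and it cannot be decided in $\ZFC$. Phillips and Weaver \cite{PW} constructed outer automorphisms from $\CH$, and Farah \cite{Fa} proved that Todor\v{c}evi\'c's Open Colouring Axiom ($\OCA$) excludes them. Other coronas behave similarly. If $A$ is separable, non-unital, and simple or stable, then $\CH$ implies that its corona has automorphisms that are not Borel (Coskey and Farah \cite{CoFa}). On the other hand, $\OCA$ and Martin's Axiom imply that all isomorphisms between coronas of separable \cstar-algebras are Borel (Vignati \cite{Vi}, building on \cite{McVi}). See \cite{FGVV} for a survey.

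Much less is known when both $\CH$ and $\OCA$ fail. Outer automorphisms exist if $\mathfrak d=\aleph_1$ and $2^{\aleph_0}<2^{\aleph_1}$ (see \cite[\S1]{Fa}). Farah and Shelah \cite{FaSh} used this to find a model in which the Calkin algebra has outer automorphisms while its commutative counterpart, $\cP(\bN)/\Fin$, has only trivial ones. Dow \cite{Dow} showed that $\cP(\bN)/\Fin$ can have only trivial automorphisms when $2^{\aleph_0}>\aleph_2$. For the Calkin algebra, all earlier proofs of rigidity known to us go through $\OCA$. This axiom implies $\mathfrak b=\aleph_2$, and the models in which it was applied satisfy $2^{\aleph_0}=\aleph_2$.

The most basic model left undecided by these results is Cohen's, obtained by adding $\aleph_2$ Cohen reals to a model of $\CH$. It satisfies $\mathfrak b=\aleph_1<\mathfrak d$. Shelah and Stepr\=ans \cite{ShSt} proved that $\cP(\bN)/\Fin$ has nontrivial automorphisms in this model, and one might expect the Calkin algebra to follow suit. It does not.

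\begin{theoalph}\label{T.A}
Let $\kappa>2^{\aleph_0}$ be a cardinal. The forcing that adds $\kappa$ Cohen reals forces that all automorphisms of the Calkin algebra are inner.
\end{theoalph}

The set theory enters through a single reflection principle, $\RC$ (Definition~\ref{D.RC}), which holds in all of these extensions (see Appendix~\ref{S.appendix}). It has consequences for many other coronas. The following is a special case of Theorem~\ref{T.main}.

\begin{theoalph}\label{T.B}
Assume $\RC$. Let $A$ and $B$ be separable, non-unital \cstar-algebras, and suppose that $A$ is simple, primitive, or stable. Then every isomorphism between the coronas of $A$ and $B$ is Borel.
\end{theoalph}

To the best of our knowledge, each of the following three consistency questions was open. The second one is the converse to the Farah--Shelah theorem mentioned above.

\begin{coralph}\label{C.C}
The assertion that all automorphisms of the Calkin algebra are inner is relatively consistent with $\ZFC$ and each of the following.
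\begin{enumerate}
\item The continuum is as large as desired.
\item $\cP(\bN)/\Fin$ has a nontrivial automorphism.
\item $\mathfrak b=\aleph_1$.
\end{enumerate}
\end{coralph}

Our method comes from the work of Calder\'on and Farah \cite{CaFa} on Naimark's problem (which has since been solved in $\ZFC$ by Tanaka \cite{Ta}). They approximate an automorphism of a separable \cstar-algebra by the conditions of a countable forcing notion, so that any Cohen real supplies a generic filter. They show that the generic automorphism relates only those ground-model pure states that it was instructed to relate, and they apply this over intermediate models that capture a part of an uncountable object. We use the same scheme to prove rigidity, with a generic multiplier in place of the generic automorphism (see \S\ref{S.forcing} and \S\ref{S.generic}). The relations that this multiplier satisfies are enough to identify certain ground-model elements of the corona. An isomorphism has to preserve these relations, and this gives a Borel definition of its ground-model part.

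Some other ideas that we use also have a history. Generic reals were first used to make automorphisms definable by Shelah \cite[Chapter~IV]{Sh}; see also \cite{FaSh} and \cite{Gh}. Theorem~\ref{T.intertwine} is a generic relative of the Johnson--Parrott theorem on essential commutants \cite{JP}. Theorem~\ref{T.copy} is modelled on the way Cohen reals trivialize coherent families of functions, as in \cite{Ka}.

\section{Preliminaries and notation}

We assume some familiarity with \cstar-algebras, forcing, and descriptive set theory, for which our references are \cite{FaBook}, \cite{Ku}, and \cite{Ke}. Forcing extensions appear only in the appendix. We count $0$ as an element of $\bN$.

\subsection{Multipliers and coronas}\label{S.mult}

The multiplier algebra of a \cstar-algebra $A$ is denoted $\cM(A)$, its corona is $\cQ(A):=\cM(A)/A$, and $\pi$ always stands for the quotient map. For $a,b\in\cM(A)$ we write $a\equiv b$ if $a-b\in A$. Irreducible representations of $A$ are tacitly extended to $\cM(A)$.

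On bounded subsets of $\cM(A)$, the algebraic operations are continuous and the norm is lower semicontinuous with respect to the strict topology. If $A$ is separable, then every closed ball $\cM(A)_{\leq r}$ is Polish in this topology. Given an approximate unit $(e_n)$, a multiplier $a$ belongs to $A$ if and only if $\|(1-e_n)a\|\to0$. Hence $A$ meets every ball in a Borel set. It follows that for every $^*$-polynomial $t$ with coefficients in $\cM(A)$, the set of tuples $\bar a$ of contractions such that $t(\bar a)\in A$ is Borel.

\subsection{Borel isomorphisms}

Let $A$ and $B$ be separable. An isomorphism $\Phi\colon\cQ(A)\to\cQ(B)$ is \emph{Borel} (or \emph{topologically trivial}) if its graph
\[
\Gamma_\Phi:=\{(a,b)\in\cM(A)_{\leq1}\times\cM(B)_{\leq1}:\Phi(\pi(a))=\pi(b)\}
\]
is a Borel set. The following theorem of $\ZFC$ is the only result on the Calkin algebra that the proof of Theorem~\ref{T.A} takes from the literature.

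\begin{theo}[Farah]\label{T.Farah}
Every Borel automorphism of the Calkin algebra is inner.
\end{theo}

Indeed, \cite[Theorem~6.1]{Fa} states that an automorphism $\Phi$ is inner if there is a C-measurable map $\Psi$ from the unitary group of $H$ into $\sB(H)$ such that $\pi\circ\Psi=\Phi\circ\pi$. The strict and strong operator topologies have the same Borel sets on $\sB(H)_{\leq1}$. So if $\Gamma_\Phi$ is Borel, the Jankov--von Neumann theorem \cite[Theorem~18.1]{Ke} provides such a map.

\subsection{Approximate units}\label{S.au}

Let $A$ be separable and non-unital. By an \emph{approximate unit} we will always mean a sequential approximate unit of positive contractions such that $e_0=0$ and $e_{n+1}e_n=e_n$ for all $n$. One is obtained by applying functional calculus to a strictly positive element. Put
\[
f_n:=e_{n+1}-e_n\qquad\text{and}\qquad f_X:=\sum_{n\in X}f_n\quad\text{for }X\subseteq\bN,
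\]
where the sum converges strictly. The $f_X$ are commuting positive contractions, $f_\bN=1$, and $f_X\in A$ when $X$ is finite. The map $X\mapsto f_X$ is strictly continuous and additive on disjoint sets.

Let $X^+$ be the set of natural numbers at distance at most $1$ from $X$, and let $X^{++}:=(X^+)^+$. Since $f_mf_n=0$ when $|m-n|\geq2$, we have
\begin{equation}\label{E.orth}
f_Xf_Y=0\ \text{ if }\operatorname{dist}(X,Y)\geq2,\qquad f_Yf_X=f_X\ \text{ if }Y\supseteq X^+.
\end{equation}
These two identities will often be used without mention. The second one gives $f_X=f_X(1-e_{l-1})$ when $\min X\geq l\geq1$, and therefore
\begin{equation}\label{E.tail}
\|f_Xc\|+\|cf_X\|\to0\quad\text{as }\min X\to\infty,\quad\text{for every }c\in A.
\end{equation}

\subsection{Nowhere unital \cstar-algebras}

\begin{defin}
A nonzero \cstar-algebra $A$ is \emph{nowhere unital} if the irreducible representations $\sigma$ of $A$ for which $\sigma[A]$ is non-unital separate the points of~$A$.
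\end{defin}

Non-unital primitive \cstar-algebras, and in particular non-unital simple ones, are nowhere unital. So are nonzero stable \cstar-algebras, since their quotients are stable.

\begin{lem}\label{L.adapted}
Let $A$ be separable and nowhere unital. Then $A$ has an approximate unit and irreducible representations $\sigma_i$, for $i\in\bN$, such that
\begin{enumerate}
\item $\|a\|=\sup_i\|\sigma_i(a)\|$ for all $a\in A$, and
\item $\|\sigma_i(f_k)\|>1/2$ whenever $i\leq k$.
\end{enumerate}
\end{lem}

We call such an approximate unit \emph{adapted}.

\begin{proof}
The direct sum of the irreducible representations with non-unital image is faithful, and hence isometric. By separability, countably many of them already satisfy (1). List these as $\sigma_i$, with repetitions if necessary. For every $e\in A$ we have $\|1-\sigma_i(e)\|\geq1$, since otherwise $\sigma_i[A]$ would contain an invertible operator and be unital.

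Take any approximate unit $(e'_m)$ and choose a subsequence $(e_k)$ by recursion, starting with $e_0=0$. Given $e_k$, the operators $\sigma_i(e'_m-e_k)$ converge strongly to $1-\sigma_i(e_k)$ as $m\to\infty$. So for all large $m$ they have norm greater than $1/2$ for every $i\leq k$. Let $e_{k+1}:=e'_m$ for such an $m$.
\end{proof}

\subsection{Cohen genericity}\label{S.cov}

The least number of meagre sets that cover $\mathbb R$ is denoted $\covM$. It is an uncountable cardinal, and we call a set \emph{small} if its cardinality is less than $\covM$. For every small family of dense subsets of a countable forcing notion, some filter meets all of its members (see \cite[\S7]{Bl}).

\section{Forcing a multiplier}\label{S.forcing}

Throughout this section and the next, $A$ is a separable, non-unital \cstar-algebra with a fixed approximate unit. We also fix a countable, dense $\bQ+i\bQ$-$^*$-subalgebra $A^\circ$ of $A$ that contains every $e_n$. The forcing notion will have a parameter that prescribes the relations to be satisfied by the generic multiplier.

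\begin{defin}
A \emph{pattern} is a family $\cC=(C_n:n\in S)$ of pairwise disjoint infinite subsets of $\bN$, with $S\subseteq\bN$, such that distinct elements of $C:=\bigcup_{n\in S}C_n$ are at distance at least $5$. The empty pattern is allowed. For $X\subseteq S$ let $C_X:=\bigcup_{n\in X}C_n$.

A multiplier $y$ is \emph{$\cC$-diagonal} if $f_{C_m}yf_{C_n}=0$ for all distinct $m$ and $n$ in $S$.
\end{defin}

\begin{defin}\label{D.poset}
For a pattern $\cC$, let $\bP(\cC)$ be the set of finite sequences
\[
p=((I_j,y_j):j<|p|)
\]
with the following properties.
\begin{enumerate}
\item Each $I_j$ is a nonempty finite interval in $\bN$, and $\min I_{j+1}\geq\max I_j+6$.
\item Each $y_j$ is a $\cC$-diagonal contraction in $A^\circ$.
\item $f_{I_j^{++}}y_j=y_j=y_jf_{I_j^{++}}$ for every $j$.
\end{enumerate}
We let $p\leq q$ if $q$ is an initial segment of $p$.
\end{defin}

Any condition can be lengthened by appending a pair $(I,0)$, with $I$ any sufficiently distant interval. So $\bP(\cC)$ is countable and atomless, and hence equivalent to the Cohen forcing.

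A filter that contains arbitrarily long conditions will be called a \emph{branch}, and identified with the infinite sequence $\kG=((I_j,y_j):j\in\bN)$ that it determines. By \S\ref{S.cov}, every small family of dense sets is met by a branch.

\begin{lem}\label{L.generic}
Let $\kG$ be a branch of $\bP(\cC)$. Then $x_\kG:=\sum_jy_j$ converges strictly to a contraction, and the following hold.
\begin{enumerate}
\item $f_Kx_\kG=f_Ky_j$ and $x_\kG f_K=y_jf_K$ for all $j$ and all $K\subseteq I_j$.
\item $f_C\,x_\kG\,f_{C_X}=f_{C_X}\,x_\kG\,f_C$ for all $X\subseteq S$.
\end{enumerate}
\end{lem}

\begin{proof}
For $i\neq j$, the sets $I_i^{++}$ and $I_j^{++}$ are at distance at least $2$. Hence $y_i^*y_j=0=y_iy_j^*$, and all partial sums are contractions. For a fixed $n$ we have $e_ny_j=0=y_je_n$ for all large $j$, and so the series converges strictly.

If $K\subseteq I_j$ and $i\neq j$, then $f_Kf_{I_i^{++}}=0$, and so $f_Ky_i=0=y_if_K$. This gives (1).

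Being a strict limit of $\cC$-diagonal contractions, $x_\kG$ is $\cC$-diagonal. Taking strict limits again, we get $f_{C_X}x_\kG f_{C_Y}=0$ whenever $X$ and $Y$ are disjoint. Therefore both sides of (2) are equal to $f_{C_X}x_\kG f_{C_X}$.
\end{proof}

\section{The generic multiplier and ground-model multipliers}\label{S.generic}

By Lemma~\ref{L.generic}, every multiplier $d$ of the form $f_{C_X}$ solves the equation $f_Cx_\kG d=dx_\kG f_C$. Our first theorem says that, modulo $A$, a solution that is given before $\kG$ and supported on $C^+$ is determined by its restrictions to the individual sets $C_n^+$. This is where we need $A$ to be nowhere unital.

\begin{theo}\label{T.intertwine}
Suppose that $A$ is nowhere unital, the approximate unit is adapted, and $\cC$ is a pattern. Let $d\in\cM(A)\setminus A$ satisfy
\begin{equation}\label{E.hyp}
f_{C^+}d\equiv d\qquad\text{and}\qquad f_{C_n^+}d\in A\ \text{ for all }n\in S.
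\end{equation}
Then there are countably many dense subsets of $\bP(\cC)$ such that every branch $\kG$ that meets them satisfies $f_Cx_\kG d\not\equiv dx_\kG f_C$.
\end{theo}

\begin{proof}
Fix $0<\e<\|\pi(d)\|$. For $k\in\bN$, let $\cD_k$ be the set of conditions $p$ for which there are $j$ with $k\leq j<|p|$ and a nonempty $K\subseteq I_j\cap C$ such that
\begin{equation}\label{E.dense1}
\|f_Ky_jd\|>\e/4\qquad\text{and}\qquad\|f_{K^+}d\|<\e/8.
\end{equation}
Suppose that $\kG$ meets every $\cD_k$, and put $c:=f_Cx_\kG d-dx_\kG f_C$. If $j$ and $K$ satisfy \eqref{E.dense1}, then $f_{K^+}f_C=f_K$, and Lemma~\ref{L.generic} gives
\[
\|f_{K^+}c\|=\|f_Ky_jd-f_{K^+}dx_\kG f_C\|>\e/8.
\]
This happens with $\min K$ arbitrarily large, and so $c\notin A$ by \eqref{E.tail}.

It remains to prove that $\cD_k$ is dense. Fix a condition $q$, which we may assume to have length at least $k$. Fix $l$ that exceeds every element of the intervals of $q$ by at least $6$. We will append one pair $(I,y)$ to $q$.

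Let $C':=C\cap[l,\infty)$. By \eqref{E.hyp} we have $f_{(C')^+}d\equiv d$, and hence $\|f_{(C')^+}d\|>\e$. By the lower semicontinuity of the norm, some finite $Z\subseteq C'$ satisfies $\|f_{Z^+}d\|>\e$. Since $f_{Z^+}d\in A$, there are one of the representations $\sigma=\sigma_i$ from Lemma~\ref{L.adapted} and a unit vector $\xi$ such that $\|\sigma(f_{Z^+}d)\xi\|>\e$.

Let $F$ be the finite set of $n$ for which $Z_n:=Z\cap C_n$ is nonempty, and let
\[
\eta_n:=\sigma(f_{Z_n^+}d)\xi\qquad\text{for }n\in F.
\]
The sets $Z_n^+$ partition $Z^+$ and are at mutual distance at least $3$. So the vectors $\eta_n$ are orthogonal, and $\sum_{n\in F}\|\eta_n\|^2>\e^2$.

We will move each $\eta_n$ to a distant part of $C_n$, on which $d$ is small. For $m\in C_n$ we have $f_{\{m\}^+}d=f_{\{m\}^{++}}f_{C_n^+}d$. By \eqref{E.hyp} and \eqref{E.tail}, the norm of this element tends to $0$ as $m\to\infty$. Since $C_n$ is infinite, for each $n\in F$ we can choose $m_n\in C_n$ such that
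\[
m_n\geq\max\{i,l\}\qquad\text{and}\qquad\|f_{\{m_n\}^+}d\|<\frac{\e}{8|F|}.
\]
Then $K:=\{m_n:n\in F\}$ satisfies the second inequality in \eqref{E.dense1}.

Since $\sigma$ is irreducible, the Kaplansky density theorem shows that the supremum of $\|\sigma(f_{m_n}^2w)\eta_n\|$ over the contractions $w\in A^\circ$ equals $\|\sigma(f_{m_n})\|^2\|\eta_n\|$. This is at least $\|\eta_n\|/4$, because $m_n\geq i$. So there are contractions $w_n\in A^\circ$ such that
\begin{equation}\label{E.sum}
\sum_{n\in F}\|\sigma(f_{m_n}^2w_n)\eta_n\|^2>\e^2/16.
\end{equation}
Let $I$ be the smallest interval that includes $Z\cup K$, and let
\[
y:=\sum_{n\in F}f_{m_n}w_nf_{Z_n^+}\in A^\circ.
\]
Any two distinct summands $u$ and $v$ satisfy $u^*v=0=uv^*$, and so $y$ is a contraction. For $n'\neq n$ we have $f_{C_{n'}}f_{m_n}=0=f_{Z_n^+}f_{C_{n'}}$, and so $y$ is $\cC$-diagonal. Also, $\min I\geq l$ and $f_{I^{++}}y=y=yf_{I^{++}}$. Thus appending $(I,y)$ to $q$ produces a condition.

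Finally,
\[
\sigma(f_Kyd)\xi=\sum_{n\in F}\sigma(f_{m_n}^2w_n)\eta_n,
\]
and the summands are orthogonal. By \eqref{E.sum} we have $\|f_Kyd\|>\e/4$, and the new condition belongs to $\cD_k$.
\end{proof}

Our second theorem concerns the empty pattern. In this case the generic multiplier agrees with any given contraction on a set that is large enough to detect any given nonzero element of the corona.

\begin{defin}
Let $\kG$ be a branch of $\bP(\emptyset)$, and let $a\in\cM(A)_{\leq1}$. Let $J_\kG(a)$ be the set of all $j$ such that
\[
\|f_{I_i}(a-x_\kG)f_{I_j}\|\leq4^{-j}\quad\text{and}\quad\|f_{I_j}(a-x_\kG)f_{I_i}\|\leq4^{-j}\qquad\text{for all }i\leq j.
\]
The \emph{agreement set} of $a$ is $Y_\kG(a):=\bigcup\{I_j:j\in J_\kG(a)\}$.
\end{defin}

\begin{theo}\label{T.copy}
The forcing notion $\bP(\emptyset)$ has the following properties.
\begin{enumerate}
\item For every branch $\kG$, the map $a\mapsto Y_\kG(a)$ is Borel, and
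\[
f_{Y_\kG(a)}(a-x_\kG)f_{Y_\kG(a)}\in A\qquad\text{for all }a\in\cM(A)_{\leq1}.
\]
\item For all $a\in\cM(A)_{\leq1}$ and $d\in\cM(A)\setminus A$, there are countably many dense sets such that every branch $\kG$ that meets them satisfies $f_{Y_\kG(a)}df_{Y_\kG(a)}\notin A$.
\end{enumerate}
\end{theo}

\begin{proof}
(1) For every $j$, the set $\{a:j\in J_\kG(a)\}$ is strictly closed. Hence the map is Borel. The displayed element is the strict sum of the elements $f_{I_i}(a-x_\kG)f_{I_j}$, for $i,j\in J_\kG(a)$. These belong to $A$ and have norm at most $4^{-\max\{i,j\}}$, and so the series converges in norm.

(2) Fix $0<\e<\|\pi(d)\|$. Let $\cD_k$ be the set of conditions $p$ for which some $j$ with $k\leq j<|p|$ satisfies the following.
\begin{enumerate}
\item[(a)] $\|f_{I_i}af_{I_j}\|\leq4^{-j}$ and $\|f_{I_j}af_{I_i}\|\leq4^{-j}$ for all $i<j$.
\item[(b)] $\|f_{I_j}(a-y_j)f_{I_j}\|\leq4^{-j}$.
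\item[(c)] $\|f_{I_j}df_{I_j}\|>\e$.
\end{enumerate}
To see that $\cD_k$ is dense, fix a condition $q$ of length $j\geq k$. For $i<j$, both $f_{I_i}a$ and $af_{I_i}$ belong to $A$. By \eqref{E.tail}, we can choose $l$ such that (a) holds for every interval $I_j$ with $\min I_j\geq l$. We may also require that $l$ exceeds every element of the intervals of $q$ by at least $6$.

We have $\|(1-e_l)d(1-e_l)\|\geq\|\pi(d)\|>\e$, and $f_{[l,m)}$ converges strictly to $1-e_l$ as $m\to\infty$. So $I_j:=[l,m)$ satisfies (c) for a large enough $m$. Choose a contraction $w\in A^\circ$ within $4^{-j}$ of $f_{I_j^+}af_{I_j^+}$, and let $y_j:=f_{I_j^+}wf_{I_j^+}$. Then (b) holds, and appending $(I_j,y_j)$ to $q$ produces a condition in $\cD_k$.

Suppose now that $\kG$ meets every $\cD_k$, and write $Y:=Y_\kG(a)$. By Lemma~\ref{L.generic}, we have $f_{I_j}x_\kG f_{I_j}=f_{I_j}y_jf_{I_j}$, and $f_{I_i}x_\kG f_{I_j}=0$ for $i\neq j$. So every $j$ that satisfies (a)--(c) belongs to $J_\kG(a)$. For such $j$ we have $f_{I_j^+}f_Y=f_{I_j}$, and hence
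\[
\|f_{I_j^+}(f_Ydf_Y)f_{I_j^+}\|=\|f_{I_j}df_{I_j}\|>\e.
\]
There are infinitely many such $j$, and \eqref{E.tail} implies that $f_Ydf_Y\notin A$.
\end{proof}

\section{A proof of Theorem~\ref{T.B}, part I: Sums along an approximate unit}

We now state the principle that lets us pass from small sets of multipliers to the entire corona.

\begin{defin}\label{D.RC}
A subset $R$ of a Polish space $\cX$ is \emph{Borel on small sets} if for every $N\subseteq\cX$ with $|N|<\covM$ there is a Borel set $\kB\subseteq\cX$ such that $R\cap N=\kB\cap N$.

The principle $\RC$ asserts that every subset of a Polish space that is Borel on small sets is Borel.
\end{defin}

Under $\CH$ the small sets are countable, and so $\RC$ fails. Its consistency is proved in Appendix~\ref{S.appendix}.

For the rest of this section, $A$ is separable and nowhere unital with an adapted approximate unit, $B$ is separable, and $\Phi\colon\cQ(A)\to\cQ(B)$ is an isomorphism. For $c\in\cM(A)$, we write $\hat c$ for a fixed element of $\cM(B)$ such that $\pi(\hat c)=\Phi(\pi(c))$. The next proposition is a theorem of $\ZFC$.

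\begin{prop}\label{P.pattern}
For every pattern $\cC=(C_n:n\in S)$, the set
\[
R_\cC:=\{(X,b)\in\cP(S)\times\cM(B)_{\leq1}:\Phi(\pi(f_{C_X}))=\pi(b)\}
\]
is Borel on small sets.
\end{prop}

\begin{proof}
Fix a small $N\subseteq\cP(S)\times\cM(B)_{\leq1}$. For each $b\in\cM(B)_{\leq1}$, choose $a_b\in\cM(A)$ such that $\Phi(\pi(a_b))=\pi(b)$, and let $d_{X,b}:=a_b-f_{C_X}$. Thus $(X,b)\in R_\cC$ if and only if $d_{X,b}\in A$.

For every $(X,b)\in N$ such that $d_{X,b}$ satisfies the assumptions of Theorem~\ref{T.intertwine}, that theorem provides countably many dense subsets of $\bP(\cC)$. The family of all these dense sets is small. Fix a branch $\kG$ that meets all of them, and let $x:=x_\kG$.

Let $\chi_X$ denote the characteristic function of $X$. Let $\kB$ be the set of all $(X,b)$ in $\cP(S)\times\cM(B)_{\leq1}$ such that $a=a_b$ satisfies
\begin{equation}\label{E.tests}
f_{C^+}a\equiv a,\qquad f_{C_n^+}a\equiv\chi_X(n)f_{C_n}\ \text{ for all }n\in S,\qquad f_Cxa\equiv axf_C.
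\end{equation}
Since $\Phi$ is an isomorphism, $(X,b)\in\kB$ if and only if the following relations hold modulo $B$:
\[
\hat f_{C^+}b\equiv b,\qquad\hat f_{C_n^+}b\equiv\chi_X(n)\hat f_{C_n}\ \text{ for all }n\in S,\qquad\hat f_C\hat xb\equiv b\hat x\hat f_C.
\]
These are countably many relations with fixed coefficients, and so $\kB$ is Borel by \S\ref{S.mult}.

By \eqref{E.orth} and Lemma~\ref{L.generic}, the multiplier $a=f_{C_X}$ satisfies \eqref{E.tests}. Therefore $R_\cC\subseteq\kB$.

Conversely, suppose that $(X,b)\in\kB\cap N$. Both $a_b$ and $f_{C_X}$ satisfy \eqref{E.tests}. By subtracting, we see that $d:=d_{X,b}$ satisfies \eqref{E.hyp} and $f_Cxd\equiv dxf_C$. By the choice of $\kG$, this is possible only if $d\in A$. Hence $(X,b)\in R_\cC$.
\end{proof}

\begin{cor}\label{C.sums}
Assume $\RC$. Then the following set is Borel:
\begin{equation}\label{E.R}
R_\Phi:=\{(X,b)\in\cP(\bN)\times\cM(B)_{\leq1}:\Phi(\pi(f_X))=\pi(b)\}.
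\end{equation}
\end{cor}

\begin{proof}
For $r<10$ let $S_r:=r+10\bN$. Partition $r+5\bN$ into infinite sets $C^r_n$, for $n\in S_r$, so that $n\in C^r_n$ for every $n$. This defines a pattern $\cC^r$, and $R_{\cC^r}$ is Borel by Proposition~\ref{P.pattern} and $\RC$.

If $X\subseteq S_r$, then $C^r_X\cap S_r=X$, and $C^r_X\setminus X$ is at distance at least $5$ from $S_r$. Hence $f_{S_r^+}f_{C^r_X}=f_X$. It follows that
\[
f_X=\sum_{r<10}f_{S_r^+}f_{C^r_{X\cap S_r}}\qquad\text{for every }X\subseteq\bN.
\]
Call a tuple $(b_r:r<10)$ of contractions in $\cM(B)$ \emph{correct for $X$} if $(X\cap S_r,b_r)\in R_{\cC^r}$ for all $r$. This is a Borel relation. Every $X$ has a correct tuple, because contractions in $\cQ(B)$ lift to contractions.

Now $(X,b)\in R_\Phi$ if and only if $b\equiv\sum_r\hat f_{S_r^+}b_r$ for some tuple correct for $X$, and if and only if this holds for every tuple correct for $X$. So $R_\Phi$ is both analytic and coanalytic, and it is Borel by Suslin's theorem \cite[Theorem~14.11]{Ke}.
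\end{proof}

\section{A proof of Theorem~\ref{T.B}, part II: The entire corona}

The second half of the argument is also a theorem of $\ZFC$, and it applies to every separable, non-unital \cstar-algebra.

\begin{prop}\label{P.whole}
Suppose that $A$ and $B$ are separable and non-unital, and that $\Phi\colon\cQ(A)\to\cQ(B)$ is an isomorphism. If the set $R_\Phi$ defined in \eqref{E.R} is Borel for some approximate unit of $A$, then $\Gamma_\Phi$ is Borel on small sets.
\end{prop}

\begin{proof}
Fix a small $N\subseteq\cM(A)_{\leq1}\times\cM(B)_{\leq1}$. As before, choose $a_b\in\cM(A)$ with $\Phi(\pi(a_b))=\pi(b)$ for each $b\in\cM(B)_{\leq1}$. For every $(a,b)\in N\setminus\Gamma_\Phi$, apply Theorem~\ref{T.copy}(2) to $a$ and $d:=a_b-a\notin A$. Fix a branch $\kG$ of $\bP(\emptyset)$ that meets all of the resulting dense sets. Write $x:=x_\kG$ and $Y(a):=Y_\kG(a)$, and let $\hat x\in\cM(B)$ be a lift of $\Phi(\pi(x))$. Define
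\[
\kB:=\{(a,b)\in\cM(A)_{\leq1}\times\cM(B)_{\leq1}:f_{Y(a)}(a_b-x)f_{Y(a)}\in A\}.
\]
By applying $\Phi$, we see that $(a,b)\in\kB$ if and only if $c(b-\hat x)c\in B$ for some, and equivalently for every, $c$ such that $(Y(a),c)\in R_\Phi$. The set $R_\Phi$ and the map $a\mapsto Y(a)$ are Borel. Hence $\kB$ is analytic and coanalytic, and therefore Borel.

By Theorem~\ref{T.copy}(1), a pair $(a,b)$ belongs to $\kB$ if and only if
\[
f_{Y(a)}(a_b-a)f_{Y(a)}\in A.
\]
This holds for all $(a,b)\in\Gamma_\Phi$. By the choice of $\kG$, it fails for all $(a,b)\in N\setminus\Gamma_\Phi$. Thus $\kB\cap N=\Gamma_\Phi\cap N$.
\end{proof}

\begin{theo}\label{T.main}
Assume $\RC$. If $A$ and $B$ are separable \cstar-algebras and $A$ is nowhere unital, then every isomorphism $\Phi\colon\cQ(A)\to\cQ(B)$ is Borel.
\end{theo}

\begin{proof}
Since $\cQ(A)\neq0$, the algebra $B$ is non-unital. Fix an adapted approximate unit of $A$, using Lemma~\ref{L.adapted}. By Corollary~\ref{C.sums}, $R_\Phi$ is Borel. By Proposition~\ref{P.whole}, $\Gamma_\Phi$ is Borel on small sets. A second application of $\RC$ shows that $\Gamma_\Phi$ is Borel.
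\end{proof}

This proves Theorem~\ref{T.B}. The case $A=B=\sK(H)$, together with Theorem~\ref{T.Farah}, gives the following.

\begin{cor}\label{C.Calkin}
The principle $\RC$ implies that all automorphisms of the Calkin algebra are inner.\qed
\end{cor}

The proofs of Theorem~\ref{T.A} and Corollary~\ref{C.C} are completed in Appendix~\ref{S.appendix}.

\section{Concluding remarks}

Over a model of $\CH$, Theorem~\ref{T.A} is optimal. Adding at most $\aleph_1$ Cohen reals preserves $\CH$, and so the extension by $\kappa$ Cohen reals contains an outer automorphism of the Calkin algebra if and only if $\kappa\leq\aleph_1$. Also, the weak diamond principle $\diamondsuit^{\mathsf{Cohen}}$ of \cite{CaFa} holds in Cohen's model. Unlike Jensen's $\diamondsuit_{\aleph_1}$, it therefore does not imply the existence of outer automorphisms.

The assumption on $A$ cannot be omitted from Theorem~\ref{T.main}. Borel automorphisms of $\cP(\bN)/\Fin$ are trivial (see \cite{Ve}), and so by \cite{ShSt} the corona of $c_0$ has automorphisms that are not Borel in Cohen's model. Proposition~\ref{P.whole} applies to $c_0$, and it is Theorem~\ref{T.intertwine} that has no commutative analogue. Its proof moves a vector arbitrarily far along the approximate unit inside a single irreducible representation. This is impossible for a direct sum of unital algebras, and we do not know the answer to the following.

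\begin{quest}
In Cohen's model, are all automorphisms of $\prod_nM_n(\mathbb C)/\bigoplus_nM_n(\mathbb C)$ Borel?
\end{quest}

Vaccaro \cite{Va} classified all endomorphisms of the Calkin algebra under $\OCA$. Our proofs use the surjectivity of $\Phi$ in order to pull $b$ back to $a_b$, and they do not apply to endomorphisms.

\begin{quest}
Does $\RC$ imply that the graph of every endomorphism of the Calkin algebra is Borel?
\end{quest}

\appendix

\section{The combinatorial principle $\RC$}\label{S.appendix}

No operator algebras are involved in the verification of $\RC$. The following lemma is folklore (compare the treatment of Cohen reals in \cite{Mi}), and we prove it for the reader's convenience.

\begin{lem}\label{L.Borel}
Let $\bP$ be a countable forcing notion and $1\leq\xi<\omega_1$. If $p\in\bP$ forces that $\dot E$ is a $\mathbf\Sigma^0_\xi$ subset of $2^\bN$, then
\[
[p,\dot E]:=\{x\in2^\bN:p\Vdash\check x\in\dot E\}
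\]
is a Borel set.
\end{lem}

\begin{proof}
We use induction on $\xi$, for all $p$ and $\dot E$ at once. If $\xi=1$, then $x\in[p,\dot E]$ if and only if for every $q\leq p$ there are $r\leq q$ and $n$ such that $r$ forces the basic open set determined by $x\restriction n$ to be included in $\dot E$.

If $\xi>1$, let $(\xi_n)$ list the nonzero ordinals below $\xi$, each of them infinitely often. There are names $\dot E_n$ such that $p$ forces that $\dot E_n$ is $\mathbf\Sigma^0_{\xi_n}$ and that $\dot E=\bigcup_n(2^\bN\setminus\dot E_n)$. Then
\[
x\in[p,\dot E]\iff(\forall q\leq p)(\exists r\leq q)(\exists n)(\forall s\leq r)\ x\notin[s,\dot E_n].
\]
In both cases all quantifiers range over countable sets, and the conclusion follows.
\end{proof}

For a set $I$, let $\Fn(I,2)$ be the forcing notion of finite partial functions from $I$ to $2$. The forcing that adds $\kappa$ Cohen reals is $\Fn(\kappa,2)$. It has the countable chain condition. So it preserves cardinals, and every nice name for a real involves only countably many coordinates.

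\begin{theo}\label{T.RC}
If $\kappa>2^{\aleph_0}$, then $\Fn(\kappa,2)$ forces $\RC$.
\end{theo}

\begin{proof}
Let $V$ be the ground model, let $\lambda:=(2^{\aleph_0})^V$, and let $G$ be a $V$-generic filter. For $I\subseteq\kappa$ in $V$, write $G_I:=G\cap\Fn(I,2)$.

In $V[G]$ we have $\covM>\lambda$. Indeed, any $\lambda$ meagre Borel sets are coded in some $V[G_I]$ with $|I|\leq\lambda$, and the remaining coordinates add a Cohen real over this model.

Every uncountable Polish space is Borel isomorphic to $2^\bN$. It therefore suffices to fix a non-Borel set $R\subseteq2^\bN$ in $V[G]$ and to find a set $N$ of cardinality at most $\lambda$ on which $R$ agrees with no Borel set. Let $\dot R$ be a name for $R$. For a Borel code $c$, write $E_c$ for the set that it codes.

Working in $V$, make the following choices.
\begin{enumerate}
\item For every nice name $\dot x$ for an element of $2^\bN$, choose a maximal antichain $\mathcal A(\dot x)$ of conditions that decide whether $\dot x\in\dot R$.
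\item For every nice name $\dot c$ for a real, choose a nice name $\dot x(\dot c)$ for an element of $2^\bN$ such that the following is forced: if $\dot c$ is a Borel code and $\dot R\neq E_{\dot c}$, then $\dot x(\dot c)$ belongs to the symmetric difference of $\dot R$ and $E_{\dot c}$.
\end{enumerate}
Each chosen object involves countably many coordinates, and a set of $\lambda$ coordinates supports only $\lambda^{\aleph_0}=\lambda$ nice names for reals. By closing off $\omega_1$ times, we obtain $I\subseteq\kappa$ of cardinality $\lambda$ with the following property. Whenever $\dot x$ and $\dot c$ are nice $\Fn(I,2)$-names, we have $\mathcal A(\dot x)\subseteq\Fn(I,2)$, and $\dot x(\dot c)$ is an $\Fn(I,2)$-name.

Let $W:=V[G_I]$ and $N:=2^\bN\cap W$. Then $|N|\leq\lambda$. By (1), the set $R_0:=R\cap N$ can be computed from $G_I$, and so it belongs to $W$. By (2), and since $R$ is not Borel,
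\begin{equation}\label{E.notBorel}
R_0\neq E_c\cap N\qquad\text{for every Borel code }c\in W.
\end{equation}

Suppose that $R_0=E\cap N$ for a Borel set $E$ in $V[G]$, say of class $\mathbf\Sigma^0_\xi$. A $\mathbf\Sigma^0_\xi$-code for $E$ belongs to $W[G_J]$ for some countable $J\subseteq\kappa\setminus I$, and $G_J$ is $W$-generic for the countable forcing notion $\Fn(J,2)$. Membership in a coded Borel set is absolute. So there are a name $\dot E\in W$ and a condition $p\in G_J$ which forces over $W$ that $\dot E$ is $\mathbf\Sigma^0_\xi$ and that $\dot E\cap\check N=\check R_0$.

In $W$ we then have $R_0=[p,\dot E]$. By Lemma~\ref{L.Borel} applied in $W$, the set $R_0$ is Borel in $W$. Any code $c\in W$ for it satisfies $R_0=E_c\cap N$, which contradicts \eqref{E.notBorel}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.A}]
Combine Theorem~\ref{T.RC} with Corollary~\ref{C.Calkin}.
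\end{proof}

\begin{proof}[Proof of Corollary~\ref{C.C}]
Add $\kappa\geq\aleph_2$ Cohen reals to a model of the Generalized Continuum Hypothesis, where $\kappa$ has uncountable cofinality. By Theorem~\ref{T.A}, all automorphisms of the Calkin algebra are inner in the extension. This model satisfies $2^{\aleph_0}=\kappa$ and $\mathfrak b=\aleph_1$ (see \cite[\S11.3]{Bl}). If $\kappa=\aleph_2$, then it contains a nontrivial automorphism of $\cP(\bN)/\Fin$ by \cite{ShSt}.
\end{proof}

\end{document}
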